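\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{dfn*}{Definition}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\snorm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\brac}[1]{\left(#1\right)}
\newcommand{\scalar}[1]{\left\langle #1 \right\rangle}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Eps}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title{Log-Concave Vectors are Gaussian Away from Cubes -\\ A Sharp Maurey--Pisier Theorem}
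\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every finite-dimensional normed space $E$, how far the expected norm of a centered log-concave vector $X$ can be from that of the Gaussian vector $G_X$ with the same covariance:
\[
\frac{1}{C\sqrt{\log (2 d_\infty(E))}} \; \E\norm{G_X} \leq \E\norm{X} \leq C\sqrt{\log (2 d_\infty(E))}\; \E\norm{G_X} .
\]
Here $C$ is a universal constant and $d_\infty(E)$ is the largest $k$ for which $\ell_\infty^k$ embeds in $E$ with distortion $2$. Both inequalities are attained, up to the value of $C$, in every space. The comparison is thus dimension-free exactly under finite cotype, with no independence or symmetry assumed of $X$. Consequently, Talagrand's Gaussian functional $\gamma_2$ computes the supremum of every log-concave linear process over the dual ball of a space of finite cotype, and an origin-symmetric convex body in isotropic position has bounded $MM^*$ whenever its norm and the dual norm have finite cotype. We also answer the question of Mendelson, Milman and Paouris on a one-sided Johnson--Lindenstrauss lemma: it holds under cotype $2$, in particular for $\ell_1^n$, and it forces cotype $2+\eps$. The proof combines the recent solution of the Kannan--Lov\'asz--Simonovits problem with a new estimate for martingales having bounded but sparse integrands.
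\end{abstract}

\section{Introduction}

Let $E = (\Real^n,\norm{\cdot})$ be a normed space and let $X$ be a centered random vector in $E$ with finite second moments. Write $G_X$ for the centered Gaussian vector with the same covariance. The quantity $\E\norm{G_X}$ is well understood: it is the expected supremum of a Gaussian process, and its order is given by Talagrand's Majorizing Measures theorem \cite{Tal87}. It is therefore natural to ask when $\E\norm{X}$ has the same order. For sums with independent coefficients the answer is classical (\cite{MP}, see also \cite[Chapter 9]{LT}):

\begin{thm*}[Maurey--Pisier]
For a Banach space the following are equivalent:
\begin{enumerate}
\item It has finite cotype.
\item It does not contain the spaces $\ell_\infty^k$ uniformly.
\item If $\xi_i$ are independent copies of a symmetric variable $\xi$ with unit variance and finite moments of all orders, and $g_i$ are independent standard Gaussians, then $\E\snorm{\sum \xi_i x_i}$ and $\E\snorm{\sum g_i x_i}$ are equivalent, with constants depending only on $\xi$ and on the space.
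\end{enumerate}
\end{thm*}

This paper removes the independence. We assume only that $X$ is log-concave, meaning that it has a log-concave density on the affine hull of its support. The wish to carry Talagrand's theory over to such vectors is what led Lata{\l}a \cite{Lat} and Mendelson--Milman--Paouris \cite{MMP} to their generalized Sudakov conjectures; see \cite{BMM,Zhang} for recent work in that direction. The earlier comparisons of $\E\norm{X}$ with $\E\norm{G_X}$ that are closest to ours are the following:
\begin{itemize}
\item Under cotype $2$ one has $\E\norm{X} \lesssim \E\norm{G_X}$, and under type $2$ the reverse inequality holds. Both follow from the central limit theorem and the equivalence of moments.
\item In a Banach lattice of finite cotype, both quantities are equivalent to the norm of a square function, by Maurey's extension of Khintchine's inequality.
\item For a general norm, Eldan--Lehec \cite{EL} proved the upper bound and Bizeul--Klartag \cite{BizK} the lower bound, with a loss of $\sqrt{\log n}$ times parameters that are now known to be bounded \cite{CK,Let,Biz,BKL}. The loss $\sqrt{\log n}$ is attained in $\ell_\infty^n$. See Bizeul \cite{Biz} and Paouris--Pathak \cite{PP} for the optimal worst-case estimates on mean-width.
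\end{itemize}

We show that the ambient dimension plays no role at all. Let $d_\infty(E)$ be the largest $k$ such that some $k$-dimensional subspace of $E$ is at Banach--Mazur distance at most $2$ from $\ell_\infty^k$, and set:
\[
\Lambda(E) := \log (2 d_\infty(E)) .
\]
The letters $c,C$ stand for positive universal constants, not necessarily the same at each appearance.

\begin{thm}[Log-Concave Maurey--Pisier Theorem] \label{thm:main}
Let $E$ be a finite-dimensional normed space. Every centered log-concave vector $X$ in $E$ satisfies:
\begin{equation} \label{eq:main}
\frac{1}{C \sqrt{\Lambda(E)}} \, \E\norm{G_X} \leq \E\norm{X} \leq C \sqrt{\Lambda(E)} \, \E\norm{G_X} .
\end{equation}
Conversely, every such $E$ carries non-zero origin-symmetric log-concave vectors $X', X''$ with:
\[
\E\norm{X'} \leq \frac{C}{\sqrt{\Lambda(E)}} \, \E\norm{G_{X'}} \;\;\; , \;\;\; \E\norm{X''} \geq c \sqrt{\Lambda(E)} \, \E\norm{G_{X''}} .
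\]
\end{thm}

As $\Lambda(E) \leq \log(2n)$, this contains the worst-case estimates above. Recall that the cotype $q$ constant $C_q(E)$, $q \in [2,\infty)$, is the best constant in the inequality $\sum \norm{x_i}^q \leq C_q(E)^q \, \E \snorm{\sum \eps_i x_i}^q$, where $\eps_i$ are independent random signs. Testing it on a copy of $\ell_\infty^k$ gives:
\begin{equation} \label{eq:cotype}
\Lambda(E) \leq 2 q \log (2 C_q(E)) .
\end{equation}
Hence a Banach space has finite cotype if and only if, on its finite-dimensional subspaces, the covariance of a centered log-concave vector determines its expected norm up to a fixed factor.

\subsection{One-Sided Johnson--Lindenstrauss Lemma}

Points $x_i \in \Real^n$ are called $L$-separated if the translates $x_i + L$ are pairwise disjoint. The program proposed in \cite{MMP} rests on a conjectural dimension reduction step, whose linear version (Part 1' there) reads as follows.

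\begin{dfn*}
An origin-symmetric convex body $K \subset \Real^n$ has the \emph{one-sided Johnson--Lindenstrauss property} with constants $(R,A,B)$ if the following holds. Let $\mu$ be an origin-symmetric log-concave probability measure with a density and with $\mu(K) \geq 1/e$, and let $\set{x_i}$ be $e^k$ points which are $K$-separated, $2B \leq k \leq n/A$. Then there are $m \leq Ak$, a linear map $T : \Real^n \rightarrow \Real^m$ and an origin-symmetric star-body $L \subset \Real^m$, such that the points $T x_i$ are $\frac{1}{R} L$-separated and $\mu(T^{-1} L) \geq e^{-k/2}$.
\end{dfn*}

This property is proved in \cite{MMP} for ellipsoids, and dimension reduction for the cross-polytope is singled out there as a significant challenge. Johnson and Naor \cite{JN} showed that the usual two-sided lemma almost characterizes Hilbert space. It turns out that the one-sided lemma almost characterizes cotype $2$.

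\begin{thm} \label{thm:JL}
Let $K \subset \Real^n$ be the unit-ball of $E$.
\begin{enumerate}
\item $K$ has the one-sided Johnson--Lindenstrauss property with $A = 2$, $B = 3$ and $R \leq C \, C_2(E) \sqrt{\log (2 C_2(E))}$.
\item Suppose that $\norm{x}_q \leq \norm{x} \leq 2 \norm{x}_q$ for all $x$ and some $q \in (2,\infty]$. If $K$ has the property with constants $(R,A,B)$, where $B \geq 1$ and $2B \leq \log n \leq n/A$, then:
\[
R \geq \frac{c \; n^{1/2 - 1/q}}{\sqrt{A \min(q,\log n)}} .
\]
\end{enumerate}
Consequently, the unit-balls of the finite-dimensional subspaces of a Banach space have the property with uniform constants if the space has cotype $2$, and only if it has cotype $q$ for every $q > 2$.
\end{thm}

\subsection{The Method}

The proof of Theorem \ref{thm:main} has three steps.
\begin{enumerate}
\item \textbf{Step 1 (Sparse Martingales)}. A stochastic integral $\int_0^1 B_t \, dW_t$ with $B_t B_t^T \leq I$ is dominated by a standard Gaussian vector. We show that if in addition $\E B_t B_t^T \leq \delta I$, then its expected norm is smaller than the Gaussian one by a factor $C \delta^{c/\Lambda(E)}$. Following the idea of Maurey and Pisier, we add many independent copies. The new difficulty is that the integrands neither commute nor are independent of the Brownian motion. We handle it by packing the copies greedily into layers of bounded operator norm.
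\item \textbf{Step 2 (Embedding)}. The Langevin diffusion represents $X$ as a stochastic integral. Convexity of the potential bounds the integrand in operator norm, and the Kannan--Lov\'asz--Simonovits (KLS) inequality makes it exponentially sparse in time.
\item \textbf{Step 3 (Comparison)}. The upper bound follows by cutting time into intervals of length about $\Lambda(E)$. For the lower bound, about $\Lambda(E)$ independent copies of $X$ dominate a Gaussian vector up to a sparse martingale, which is then absorbed.
\end{enumerate}

The use of martingale embeddings for this problem goes back to Eldan and Lehec \cite{EL}. In \cite{EL,BizK} the integrand is controlled in \emph{all} directions at once, and this is the source of the $\log n$. Here bad directions are allowed, provided that they are rare. The only deep result used in the proof of Theorem \ref{thm:main} is the KLS inequality, which is quoted from the recent preprints \cite{BaKa,BKL}.

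\subsection{Results}

The results are arranged as follows:
\begin{enumerate}
\item Sections \ref{sec:sparse}--\ref{sec:compare} carry out the three steps and prove Theorem \ref{thm:main}.
\item In Section \ref{sec:app} we deduce a Majorizing Measures theorem for log-concave processes in terms of the \emph{Euclidean} functional $\gamma_2$, and non-commutative Khintchine inequalities with log-concave coefficients. We also prove that an origin-symmetric convex body $K$ in isotropic position satisfies:
\[
M(K) M^*(K) \leq C \sqrt{\Lambda(K) \Lambda(K^\circ)} .
\]
This replaces the dimension in Bizeul's bound $C \log n$ \cite{Biz} by the dimensions of the largest cubes in the space and in its dual.
\item Section \ref{sec:JL} proves Theorem \ref{thm:JL}, and Section \ref{sec:conclude} collects some remarks.
\end{enumerate}

\section{Notation} \label{sec:notation}

The Euclidean norm is $\abs{\cdot}$, and $G$ denotes a standard Gaussian vector in $\Real^n$. Throughout Sections \ref{sec:notation}--\ref{sec:compare} the space $E = (\Real^n,\norm{\cdot})$ is fixed, and:
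\[
\ell := \E \norm{G} .
\]
Inequalities between symmetric matrices are in the positive semi-definite order, and $1_J(S)$ is the spectral projection of $S$ corresponding to $J \subset \Real$. A random vector is isotropic if it is centered with covariance $I$. For an origin-symmetric convex body $K$ we write $\norm{\cdot}_K$ for its norm, $h_K$ for its support function, $K^\circ$ for its polar, and $\Lambda(K) := \Lambda(\Real^n,\norm{\cdot}_K)$.

\subsection{The Spectral Gap}

The following theorem is due to Balasubramanian--Kasiviswanathan \cite{BaKa}, Bizeul--Klartag--Lehec \cite{BKL} and Song--Zhang (see the account in \cite{KL}).

\begin{thm}[KLS Inequality] \label{thm:KLS}
There is a universal constant $\lambda \in (0,1]$ such that for every $n$, every isotropic log-concave probability measure $\mu$ on $\Real^n$ and every locally Lipschitz $f \in L^2(\mu)$:
\[
\lambda \, {\rm Var}_\mu(f) \leq \int \abs{\nabla f}^2 d\mu .
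\]
\end{thm}

\subsection{Stochastic Integrals}

By an \emph{integrand} we mean a bounded, progressively measurable process of $n \times d$ matrices $B_t$, on a filtered probability space carrying a Brownian motion $W$ in $\Real^d$. The space and the dimension $d$ are arbitrary. The next comparison is well known; see Hajek \cite{Haj} and the argument of Maurey in \cite{EL}.

\begin{lem} \label{lem:compare}
Let $Y = \int_0^1 B_t \, dW_t$ and $a > 0$. If $B_t B_t^T \leq a^2 I$ for all $t$, then $\E \norm{Y} \leq a \ell$. If $B_t B_t^T \geq a^2 I$ for all $t$, then $\E \norm{Y} \geq a \ell$.
\end{lem}
\begin{proof}
Set $u(t,x) := \E \snorm{x + a \sqrt{1-t} \, G}$. For $t<1$ this function is smooth, it is convex and Lipschitz in $x$, and $\partial_t u + \frac{a^2}{2} \Delta u = 0$. With $Y_t := \int_0^t B_s \, dW_s$, It\^o's formula gives:
\[
\E \, u(t,Y_t) - a \ell = \frac{1}{2} \, \E \int_0^t \tr \brac{ (B_s B_s^T - a^2 I) \nabla^2 u(s,Y_s) } ds .
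\]
Since $\nabla^2 u \geq 0$, the right-hand side has the required sign in both cases. Let $t \uparrow 1$.
\end{proof}

\subsection{Cubes and Random Signs}

The parameter $\Lambda(E)$ enters only through the following lemma. It is a form of the Alon--Milman theorem \cite{AM}. We include a proof, which uses random selectors as in \cite{Tal95} and the blocking argument of James \cite{James}.

\begin{lem} \label{lem:N}
There is an integer $N \geq 2$ with $\log(4N) \leq C \Lambda(E)$, such that for all $x_1,\ldots,x_N \in E$:
\begin{equation} \label{eq:N}
\frac{1}{N} \sum_{j=1}^N \norm{x_j} \leq \frac{1}{10} \, \E \Big\Vert \sum_{j=1}^N \eps_j x_j \Big\Vert .
\end{equation}
\end{lem}
\begin{proof}
We first claim that if $r \geq 100$ unit vectors $x_1,\ldots,x_r$ satisfy $\E \snorm{\sum \eps_i x_i} \leq 20$, then $d_\infty(E) \geq c r^c$.

Let $u$ range over the unit-ball of $E^*$. By the Cauchy--Schwarz and Khintchine inequalities, $\sum_i \abs{u(x_i)} \leq C \sqrt{r}$. Let $\delta_i$ be independent $\set{0,1}$-valued variables with mean $r^{-1/2}$. Symmetrization and the contraction principle \cite[Theorem 4.12]{LT} give:
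\[
\E \sup_u \sum_i \delta_i \abs{u(x_i)} \leq C + 2 \, \E \sup_u \Big\vert \sum_i \eps_i \delta_i \abs{u(x_i)} \Big\vert \leq C + 4 \, \E \Big\Vert \sum_i \eps_i \delta_i x_i \Big\Vert \leq C' .
\]
By the Markov and Chebyshev inequalities, we may therefore select at least $\sqrt{r}/2$ of the vectors so that the selected family $\set{y_i}$ satisfies:
\[
D(\set{y_i}) := \max_{\abs{a_i} \leq 1} \Big\Vert \sum_i a_i y_i \Big\Vert \leq 2 C' .
\]

Any family of $s$ unit vectors with value $D$ yields a family of $\lfloor \sqrt{s} \rfloor$ unit vectors with value at most $\sqrt{D}$. Indeed, form $\lfloor \sqrt{s} \rfloor$ disjoint blocks of that same size. If some block has value at most $\sqrt{D}$, take it. Otherwise every block has a combination, with coefficients in $[-1,1]$, of norm larger than $\sqrt{D}$, and we take these combinations after normalizing them. A bounded number of repetitions produces at least $c r^c$ unit vectors $y_i$ with $D \leq 4/3$. If $\max_i \abs{a_i} = \abs{a_j} = 1$, then:
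\[
\frac{4}{3} \geq \Big\Vert \sum_i a_i y_i \Big\Vert \geq 2 - \Big\Vert \sum_{i \neq j} a_i y_i - a_j y_j \Big\Vert \geq \frac{2}{3} ,
\]
which proves the claim.

Thus there is $r$ with $\log r \leq C \Lambda(E)$ such that any $r$ unit vectors satisfy $\E \snorm{\sum \eps_i x_i} > 20$. Put $N := 20 r$. Given $x_1,\ldots,x_N$, arranged so that their norms decrease, write $\rho := \E \snorm{\sum_{j \leq N} \eps_j x_j}$. The contraction principle gives $\norm{x_1} \leq \rho$ and $20 \norm{x_r} \leq \rho$. The left-hand side of (\ref{eq:N}) is then at most $(r/N) \rho + \rho/20 = \rho/10$.
\end{proof}

From now on $N$ is the integer provided by Lemma \ref{lem:N}.

\section{Step 1 - Sparse Martingales} \label{sec:sparse}

For $\delta \in (0,1]$, let $\M(\delta)$ be the class of all random vectors $Y = \int_0^1 B_t \, dW_t$ whose integrand satisfies:
\[
B_t B_t^T \leq I \;\;\; \text{and} \;\;\; \E B_t B_t^T \leq \delta I \;\;\; \forall t .
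\]

\begin{thm} \label{thm:sparse}
For all $\delta \in (0,1]$ and $Y \in \M(\delta)$:
\[
\E \norm{Y} \leq e^2 \, \delta^{1/\log(4N)} \, \ell .
\]
\end{thm}

In the commutative setting one would use the fact that $N$ independent events of probability $\delta \ll 1/N$ rarely overlap $m$ times. The following lemma is a substitute for matrices. It is important that its estimates hold in the operator order and do not involve $n$.

\begin{lem}[Packing into Layers] \label{lem:layers}
There are Borel maps which assign to $n \times n$ matrices $0 \leq P_1,\ldots,P_N \leq I$ contractions $Q_{m,j}$, $1 \leq m,j \leq N$, with the following properties. Write $S_m := \sum_{j=1}^N Q_{m,j} P_j Q_{m,j}^T$.
\begin{enumerate}
\item $\sum_{m=1}^N Q_{m,j} = I$ for every $j$.
\item $S_m \leq 2 I$ for every $m$.
\item If the $P_j$ are independent random matrices with $\E P_j \leq \delta I$ and $4 N \delta \leq 1$, then $\E S_m \leq (4 N \delta)^m I$ for every $m$.
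\end{enumerate}
\end{lem}
\begin{proof}
We insert $P_1,\ldots,P_N$ one after the other. Let $S_{m,j}$ denote the load of layer $m$ after $j$ insertions, starting from $S_{m,0} := 0$. At insertion $j$, each layer accepts the directions in which its load is at most $1$, and passes the others on to the next layer. Formally, put $R_{0,j} := I$, and for $m = 1,\ldots,N$:
\begin{align*}
\Pi_{m,j} & := 1_{(1,\infty)}(S_{m,j-1}) , & R_{m,j} & := \Pi_{m,j} R_{m-1,j} , \\
Q_{m,j} & := (I - \Pi_{m,j}) R_{m-1,j} , & S_{m,j} & := S_{m,j-1} + Q_{m,j} P_j Q_{m,j}^T .
\end{align*}
Then $S_m = S_{m,N}$ and $Q_{m,j} = R_{m-1,j} - R_{m,j}$. The matrices $R_{m,j}$ and $Q_{m,j}$ are contractions, and they depend only on $P_1,\ldots,P_{j-1}$.

\smallskip
(1) By induction on $j$, $S_{m,j} = 0$ for $m > j$. Indeed, if $S_{m,j-1} = 0$ for $m \geq j$, then $\Pi_{j,j} = 0$, so $R_{m,j} = 0$ for $m \geq j$ and $Q_{m,j} = 0$ for $m > j$. In particular $R_{N,j} = 0$, and the sum $\sum_m Q_{m,j}$ telescopes to $I$.

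\smallskip
(2) Suppose that $S_{m,j-1} \leq 2I$ and abbreviate $\Pi = \Pi_{m,j}$. The spectral theorem gives $S_{m,j-1} \leq 2 \Pi + (I - \Pi)$. Since $Q_{m,j}$ is a contraction whose range lies in that of $I - \Pi$, we have $Q_{m,j} P_j Q_{m,j}^T \leq I - \Pi$. Adding these, $S_{m,j} \leq 2I$.

\smallskip
(3) Let $s_m$ be the operator norm of $\E S_m$. As $P_j$ is independent of $Q_{m,j}$:
\[
\E S_m \leq \delta \sum_{j=1}^N \E \, Q_{m,j} Q_{m,j}^T ,
\]
and in particular $s_1 \leq N \delta$. For $m \geq 1$ we have $R_{m,j} R_{m,j}^T \leq \Pi_{m,j} \leq S_{m,j-1} \leq S_m$. Hence for $m \geq 2$:
\[
Q_{m,j} Q_{m,j}^T \leq 2 R_{m-1,j} R_{m-1,j}^T + 2 R_{m,j} R_{m,j}^T \leq 2 S_{m-1} + 2 S_m .
\]
It follows that $s_m \leq 2 N \delta (s_{m-1} + s_m)$. Since $2 N \delta \leq 1/2$, this gives $s_m \leq 4 N \delta \, s_{m-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Set $\varphi(\delta) := \sup \set{ \E \norm{Y} / \ell \; ; \; Y \in \M(\delta) }$. Lemma \ref{lem:compare} gives $\varphi \leq 1$. We claim that:
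\begin{equation} \label{eq:recursion}
4 N \delta \leq 1 \;\;\; \Rightarrow \;\;\; \varphi(\delta) \leq \frac{\sqrt{2}}{10} \sum_{m=1}^N \varphi\brac{(4 N \delta)^m} .
\end{equation}

Given $Y \in \M(\delta)$, take independent copies $Y^j = \int_0^1 B^j_t \, dW^j_t$, $j = 1,\ldots,N$, on a product space. Take also independent signs $\eps_j$, which we include in the filtration at time $0$. For each fixed $t$, apply Lemma \ref{lem:layers} to the independent matrices $P_j(t) := B^j_t (B^j_t)^T$. The resulting $Q_{m,j}(t)$ are progressively measurable, being Borel functions of the $P_j(t)$. Define:
\[
Z_m := \sum_{j=1}^N \int_0^1 \eps_j \, Q_{m,j}(t) B^j_t \, dW^j_t .
\]
By (1), $\sum_m Z_m = \sum_j \eps_j Y^j$. Each $Z_m$ is an integral against the Brownian motion $(W^1,\ldots,W^N)$, and its integrand multiplied by its transpose equals $S_m(t)$. So $Z_m / \sqrt{2} \in \M((4N\delta)^m)$ by (2) and (3). Applying (\ref{eq:N}) conditionally on the $Y^j$, we obtain:
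\[
\E \norm{Y} \leq \frac{1}{10} \, \E \Big\Vert \sum_{j=1}^N \eps_j Y^j \Big\Vert \leq \frac{1}{10} \sum_{m=1}^N \E \norm{Z_m} \leq \frac{\sqrt{2}}{10} \sum_{m=1}^N \varphi\brac{(4 N \delta)^m} \ell ,
\]
which is (\ref{eq:recursion}).

It remains to solve this recursion. Put $\alpha := 1 / \log(4N) \leq 1/2$ and $b := \sup_{0 < \delta \leq 1} \varphi(\delta) \delta^{-\alpha}$. Every $Y \in \M(\delta)$ has $\E \abs{Y}^2 \leq n \delta$, and all norms on $\Real^n$ are equivalent, so $b$ is finite. If $\delta \geq (4N)^{-2}$, then $\varphi(\delta) \delta^{-\alpha} \leq e^2$. If $\delta < (4N)^{-2}$, then $(4 N \delta)^\alpha = e \delta^\alpha \leq 1/e$, and (\ref{eq:recursion}) yields:
\[
\varphi(\delta) \leq \frac{\sqrt{2}}{10} \, b \sum_{m \geq 1} (e \delta^{\alpha})^m \leq \frac{\sqrt{2}}{10} \cdot \frac{e}{1 - 1/e} \, b \, \delta^\alpha \leq \frac{2}{3} \, b \, \delta^\alpha .
\]
Hence $b \leq \max(e^2, \frac{2}{3} b)$, that is, $b \leq e^2$.
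\end{proof}

\section{Step 2 - The Langevin Embedding} \label{sec:embed}

In this section $\mu = e^{-V} dx$ is an isotropic probability measure on $\Real^n$, where $V$ is smooth and convex with bounded Hessian. Let $(X_t)_{t \geq 0}$ be the stationary solution of:
\[
dX_t = \sqrt{2} \, dW_t - \nabla V(X_t) \, dt \;\; , \;\; X_0 \sim \mu .
\]
Its semigroup $(\mathcal{P}_s)$ is self-adjoint on $L^2(\mu)$, with generator $\Delta - \scalar{\nabla V , \nabla \,\cdot\,}$ and Dirichlet form $\int \abs{\nabla f}^2 d\mu$. We refer to \cite{BGL} for these standard facts. Set:
\[
F_s(x) := \E ( X_s \mid X_0 = x ) ,
\]
and let $J_s(x)$ be the Jacobian matrix of $F_s$ at $x$.

\begin{prop} \label{prop:embed}
For every $T > 0$:
\begin{equation} \label{eq:embed}
X_T = F_T(X_0) + \sqrt{2} \int_0^T J_{T-t}(X_t) \, dW_t .
\end{equation}
Moreover, with $\lambda$ as in Theorem \ref{thm:KLS} and $\kappa := \lambda e^{-4} / 2$:
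\begin{enumerate}
\item $J_s(x) J_s(x)^T \leq I$ for all $s$ and $x$.
\item $\int J_s J_s^T d\mu \leq e^{-2 \lambda s} I$ and $\int \abs{F_s}^2 d\mu \leq n e^{-2 \lambda s}$ for all $s \geq 0$.
\item $\int J_s J_s^T d\mu \geq \kappa I$ for all $s \in [0,1]$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\nabla V$ is monotone, the distance between two solutions driven by the same Brownian motion does not increase. So $F_s$ is $1$-Lipschitz, which is (1). For $s > 0$ the function $F_s(x)$ is smooth and solves the backward Kolmogorov equation. Applying It\^o's formula to the martingale $F_{T-t}(X_t)$ and letting $t \uparrow T$ gives (\ref{eq:embed}).

Fix a unit vector $\theta$ and let $f(x) = \scalar{x,\theta}$, so that $\scalar{F_s,\theta} = \mathcal{P}_s f$ and $J_s^T \theta = \nabla \mathcal{P}_s f$. Let $\omega$ be the spectral measure of minus the generator at $f$. By isotropy, $f$ has mean zero and $\int f^2 d\mu = \int \abs{\nabla f}^2 d\mu = 1$. Thus $\omega$ is a probability measure with mean $1$, and by Theorem \ref{thm:KLS} it is supported in $[\lambda,\infty)$. We have:
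\[
\int \scalar{F_s,\theta}^2 d\mu = \int e^{-2rs} d\omega(r) \;\;\; , \;\;\; \int \abs{J_s^T \theta}^2 d\mu = \int r e^{-2 r s} d\omega(r) .
\]
Both integrals are at most $e^{-2 \lambda s}$, which gives (2). Markov's inequality gives $\omega([\lambda,2]) \geq 1/2$, and (3) follows.
\end{proof}

\section{Step 3 - Comparison with the Gaussian} \label{sec:compare}

We now prove Theorem \ref{thm:main}. Replacing $E$ by the linear span of the support of $X$ does not increase $\Lambda(E)$. After a linear change of variables we may therefore assume that $X$ is isotropic in $\Real^n$, so that $\E \norm{G_X} = \ell$.

For $s > 0$ and $G$ independent of $X$, the vector $(X + \sqrt{s} G)/\sqrt{1+s}$ is isotropic and log-concave, and its potential is smooth with Hessian at most $(1+1/s) I$. Its expected norm tends to $\E \norm{X}$ as $s \rightarrow 0$. So we may also assume that the law $\mu$ of $X$ is as in Section \ref{sec:embed}.

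\subsection{The Upper Bound}

Let $\tau := \log(4N) / (2 \lambda)$, and take $T = k \tau$ in (\ref{eq:embed}), where $k$ is a positive integer. For $j = 0,\ldots,k-1$, set:
\[
Y_j := \int_{T - (j+1) \tau}^{T - j \tau} J_{T-t}(X_t) \, dW_t .
\]
On this interval $T - t \geq j \tau$, and $X_t \sim \mu$. By Proposition \ref{prop:embed} and Brownian scaling, $Y_j / \sqrt{\tau} \in \M((4N)^{-j})$. Theorem \ref{thm:sparse} then gives $\E \norm{Y_j} \leq \sqrt{\tau} \, e^{2-j} \ell$, and hence:
\[
\E \norm{X} = \E \norm{X_T} \leq \E \norm{F_T(X_0)} + \sqrt{2 \tau} \sum_{j \geq 0} e^{2-j} \, \ell .
\]
The first term on the right tends to zero as $k \rightarrow \infty$, by Proposition \ref{prop:embed} (2). Since $\tau \leq C \Lambda(E)$, this is the upper bound in (\ref{eq:main}).

\subsection{The Lower Bound}

We need a deviation estimate in the operator order. The usual counting of words provides it, with no dependence on $n$.

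\begin{lem} \label{lem:words}
Let $0 \leq P_1,\ldots,P_m \leq I$ be independent random matrices, and set $H := \sum_{j=1}^m (P_j - \E P_j)$. Then $\E H^{2p} \leq (e m p)^p I$ for every integer $1 \leq p \leq m$.
\end{lem}
\begin{proof}
Expand $H^{2p}$ into words in the matrices $P_j - \E P_j$. Each word has operator norm at most $1$. A word in which some index occurs exactly once has mean zero. Any other word uses at most $p$ distinct indices, and the number of such words is at most $\binom{m}{p} p^{2p} \leq (e m p)^p$.
\end{proof}

Take $T = 1$ in (\ref{eq:embed}) and let:
\[
Y := \int_0^1 J_{1-t}(X_t) \, dW_t = \frac{X_1 - \E(X_1 \mid X_0)}{\sqrt{2}} .
\]
By Jensen's inequality, $\E \norm{Y} \leq \sqrt{2} \, \E \norm{X}$. Fix a universal constant $a \geq 1$ with $e^{2-a} \leq \frac{1}{2} \sqrt{\kappa/2}$, and set:
\[
p := \lceil a \log(4N) \rceil \;\;\; , \;\;\; m := \lceil 4 e^2 p / \kappa^2 \rceil .
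\]
Then $p \leq m \leq C \Lambda(E)$.

Let $Y^j = \int_0^1 B^j_t \, dW^j_t$, $j = 1,\ldots,m$, be independent copies of $Y$, and put $P_j(t) := B^j_t (B^j_t)^T$. By Proposition \ref{prop:embed}, $0 \leq P_j(t) \leq I$ and $\E P_j(t) \geq \kappa I$. Define:
\[
H_t := \sum_{j=1}^m (P_j(t) - \E P_j(t)) \;\;\; , \;\;\; \Pi_t := 1_{(-\infty,-\kappa m/2)}(H_t) .
\]
Since $H_t \geq -m I$, the spectral theorem gives $H_t \geq -\frac{\kappa m}{2} I - m \Pi_t$. Consequently:
\begin{equation} \label{eq:fill}
\sum_{j=1}^m P_j(t) + m \Pi_t \geq \frac{\kappa m}{2} I .
\end{equation}
On the other hand $\Pi_t \leq (2 H_t / (\kappa m))^{2p}$, so by Lemma \ref{lem:words}:
\[
\E \Pi_t \leq \brac{\frac{4 e p}{\kappa^2 m}}^p I \leq e^{-p} I .
\]

Let $W'$ be a further independent Brownian motion in $\Real^n$, and set $Z := \int_0^1 \Pi_t \, dW'_t$. Then $Z \in \M(e^{-p})$, and Theorem \ref{thm:sparse} gives:
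\[
\E \norm{Z} \leq e^{2-a} \ell \leq \frac{1}{2} \sqrt{\kappa/2} \; \ell .
\]
By (\ref{eq:fill}), the second assertion of Lemma \ref{lem:compare} applies to $\sum_j Y^j + \sqrt{m} Z$. It yields:
\[
\sqrt{\frac{\kappa m}{2}} \; \ell \leq \E \Big\Vert \sum_{j=1}^m Y^j + \sqrt{m} Z \Big\Vert \leq \sqrt{2} \, m \, \E \norm{X} + \frac{1}{2} \sqrt{\frac{\kappa m}{2}} \; \ell .
\]
Therefore $\ell \leq 4 \sqrt{m / \kappa} \; \E \norm{X} \leq C \sqrt{\Lambda(E)} \, \E \norm{X}$, which is the lower bound in (\ref{eq:main}).

\subsection{Sharpness in Every Space}

Let $k = d_\infty(E)$, and choose $y_1,\ldots,y_k \in E$ with $\max \abs{a_i} \leq \snorm{\sum a_i y_i} \leq 2 \max \abs{a_i}$. Let $X' = \sum \xi_i y_i$ and $X'' = \sum \eta_i y_i$, where the coefficients are independent with variance one, the $\xi_i$ being uniform on a symmetric interval and the $\eta_i$ two-sided exponential. Both vectors have the Gaussian counterpart $\sum g_i y_i$, whose expected norm is of order $\sqrt{\log(2k)}$. However, $\E \norm{X'} \leq 2 \sqrt{3}$ and $\E \norm{X''} \geq c \log(2k)$. This completes the proof of Theorem \ref{thm:main}. \qed

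\section{Suprema, Matrices and the Isotropic Position} \label{sec:app}

\subsection{Majorizing Measures and Sudakov Minoration}

Let $\mu$ be a centered log-concave probability measure with a density on $\Real^n$. Set $d_\mu(s,t) := (\int \scalar{s-t,x}^2 d\mu(x))^{1/2}$, and let $\gamma_2$ be Talagrand's functional. As in \cite{MMP}, $Z_2(\mu)$ is the ellipsoid with support function $d_\mu(\cdot,0)$, $I_1(\mu,K) := \int \norm{x}_K d\mu$, and $M(K_1,K_2)$ is the largest number of $K_2$-separated points in $K_1$.

\begin{cor} \label{cor:gamma2}
For every origin-symmetric convex body $K \subset \Real^n$:
\[
\frac{\gamma_2(K,d_\mu)}{C \sqrt{\Lambda(K^\circ)}} \leq \int \sup_{t \in K} \scalar{t,x} d\mu(x) \leq C \sqrt{\Lambda(K^\circ)} \; \gamma_2(K,d_\mu) ,
\]
and:
\[
M(Z_2(\mu) , t \, I_1(\mu,K) K) \leq \exp \brac{C \Lambda(K) / t^2} \;\;\; \forall t > 0 .
\]
\end{cor}
\begin{proof}
For the Gaussian measure with the same covariance as $\mu$, and with $\Lambda$ replaced by $1$, these are the Majorizing Measures theorem \cite{Tal87} and the dual Sudakov inequality \cite[Section 3.3]{LT}. Apply Theorem \ref{thm:main} to the norms $h_K$ and $\norm{\cdot}_K$, respectively.
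\end{proof}

\subsection{Non-Commutative Khintchine Inequalities}

For $1 \leq p < \infty$, the Schatten class $S_p$ has cotype $\max(p,2)$ with a universally bounded constant \cite{TJ}. By (\ref{eq:cotype}), its finite-dimensional subspaces have $\Lambda \leq C p$. Linear images of log-concave vectors are log-concave, so we obtain:

\begin{cor}
Let $(X_1,\ldots,X_n)$ be isotropic and log-concave, and let $A_1,\ldots,A_n$ be matrices of any common size. For $1 \leq p < \infty$:
\[
\frac{1}{C \sqrt{p}} \, \E \Big\Vert \sum g_i A_i \Big\Vert_{S_p} \leq \E \Big\Vert \sum X_i A_i \Big\Vert_{S_p} \leq C \sqrt{p} \; \E \Big\Vert \sum g_i A_i \Big\Vert_{S_p} .
\]
\end{cor}

The inequalities of Lust-Piquard and Pisier \cite{LP} therefore hold for log-concave coefficients in the whole range $1 \leq p < \infty$, including the trace class.

\subsection{The Isotropic Position}

Let $M(K)$ and $M^*(K)$ be the averages of $\norm{\cdot}_K$ and $h_K$ over the unit sphere. Up to universal constants, they equal $\E \norm{G}_K / \sqrt{n}$ and $\E h_K(G) / \sqrt{n}$.

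\begin{thm} \label{thm:MM}
Let $K \subset \Real^n$ be an origin-symmetric convex body whose uniform probability measure is isotropic. Then:
\[
M(K) \leq C \sqrt{\Lambda(K) / n} \;\;\; , \;\;\; M^*(K) \leq C \sqrt{n \Lambda(K^\circ)} .
\]
In particular, $M(K) M^*(K) \leq C \sqrt{\Lambda(K) \Lambda(K^\circ)}$.
\end{thm}
\begin{proof}
Let $X$ be uniform in $K$. Since $\E \norm{X}_K \leq 1$, the first estimate is the lower bound in (\ref{eq:main}).

For the second, let $s > 0$ and $Y := X + s G$, with $G$ independent of $X$. Let $\rho$ be the density of $Y$ and $\phi_s$ that of $sG$. Differentiating the Gaussian kernel gives $\E(G \mid Y) = - s \nabla \rho(Y) / \rho(Y)$. As $G = (Y-X)/s$, it follows that:
\begin{equation} \label{eq:score}
G = - s \, \frac{\nabla \rho(Y)}{\rho(Y)} - \frac{X - \E(X \mid Y)}{s} .
\end{equation}
Write $\nu$ for the outer unit normal of $K$. By the divergence theorem, $\nabla \rho(y) = - \frac{1}{{\rm vol}(K)} \int_{\partial K} \phi_s(y-x) \nu(x) \, dx$. Since $h_K$ is a norm and $h_K(\nu(x)) = \scalar{x,\nu(x)}$:
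\[
\E \, h_K \brac{ \frac{\nabla \rho(Y)}{\rho(Y)} } = \int h_K(\nabla \rho(y)) \, dy \leq \frac{1}{{\rm vol}(K)} \int_{\partial K} \scalar{x,\nu(x)} dx = n .
\]
We now use (\ref{eq:score}), Jensen's inequality, and the upper bound in (\ref{eq:main}) for the norm $h_K$:
\[
\E h_K(G) \leq s n + \frac{2}{s} \, \E h_K(X) \leq s n + \frac{2 C \sqrt{\Lambda(K^\circ)}}{s} \, \E h_K(G) .
\]
The choice $s = 4 C \sqrt{\Lambda(K^\circ)}$ gives $\E h_K(G) \leq 2 s n$, as required.
\end{proof}

Thus finite cotype of the space alone gives the optimal order of $M(K)$, and finite cotype of its dual alone gives the optimal order of $M^*(K)$. No $K$-convexity constant appears. For the cube and the cross-polytope, the bound on the product is $C \sqrt{\log (2n)}$, which is the correct order.

\section{Separation Dimension Reduction: Cotype 2} \label{sec:JL}

\subsection{The Positive Part}

The point is that under cotype $2$, a massive convex body contains a multiple of a massive ellipsoid.

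\begin{prop} \label{prop:ellipsoid}
Let $K \subset \Real^n$ be the unit-ball of $E$, and let $\mu$ be an origin-symmetric log-concave probability measure with a density, such that $\mu(K) \geq 1/e$. Then there is an origin-symmetric ellipsoid $\Eps$ with:
\[
\mu(\Eps) \geq 1/2 \;\;\; , \;\;\; \Eps \subset R_0 K \;\;\; , \;\;\; R_0 := C \, C_2(E) \sqrt{\log (2 C_2(E))} .
\]
\end{prop}
\begin{proof}
We may assume that $\mu$ is isotropic. The condition $\mu(K) \geq 1/e$ implies $I_1(\mu,K) \leq C$ \cite[Lemma 2.1]{MMP}. By Theorem \ref{thm:main} and (\ref{eq:cotype}), $\ell = \E \norm{G} \leq C \sqrt{\log (2 C_2(E))}$.

If $\sum a_i a_i^T \leq I$, then $\sum g_i a_i$ has covariance at most $I$, so its expected norm is at most $\ell$. By the definition of cotype, Kahane's inequality and the comparison of signs with Gaussians:
\[
\Big( \sum \norm{a_i}^2 \Big)^{1/2} \leq C \, C_2(E) \, \E \Big\Vert \sum g_i a_i \Big\Vert \leq C \, C_2(E) \, \ell =: \beta .
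\]
In other words, the identity map $\ell_2^n \rightarrow E$ has $2$-summing norm at most $\beta$. Pietsch's domination theorem provides a probability measure $\omega$ on the Euclidean unit-ball with $\norm{x}^2 \leq \beta^2 \int \scalar{x,\theta}^2 d\omega(\theta)$ for all $x$. The ellipsoid $\Eps := \set{x \; ; \; \int \scalar{x,\theta}^2 d\omega(\theta) \leq 2}$ is contained in $\sqrt{2} \beta K$, and $\mu(\Eps) \geq 1/2$ by isotropy and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:JL} (1)]
We use the ellipsoidal case, which is \cite[Corollary 7.3]{MMP} after a linear change of variables. It states that if $e^k$ points, $1 \leq k \leq n$, are $\Eps$-separated and $\mu(\Eps) \geq 1/e$, then there are a linear map $T : \Real^n \rightarrow \Real^{\lceil k \rceil}$ and a Euclidean ball $L$, such that the images of the points are $\frac{1}{C} L$-separated and $\mu(T^{-1} L) \geq 1/(4e)$.

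Take $\Eps$ from Proposition \ref{prop:ellipsoid}. If the points $x_i$ are $K$-separated, then the points $R_0 x_i$ are $\Eps$-separated. We obtain $T$ and $L$ such that the points $T x_i$ are $\frac{1}{C R_0} L$-separated. For $k \geq 6$ we have $\lceil k \rceil \leq 2k$ and $1/(4e) \geq e^{-k/2}$.
\end{proof}

\subsection{The Negative Part}

The obstruction already occurs for a Gaussian measure and the coordinate vectors. We state it so that it also covers the full version of the program in \cite[Section 5]{MMP}, where only $e^l$ of the points need remain separated. The proof is the shift argument behind Talagrand's proof of the dual Sudakov inequality \cite[Section 3.3]{LT}.

\begin{prop} \label{prop:negative}
Let $\mu$ be the law of $\sigma G$, and let $\mathcal{I} \subset \set{1,\ldots,n}$ have at least $e^l$ elements, $l > 0$. Let $T : \Real^n \rightarrow \Real^m$ be linear with $m \leq A l$, and let $L \subset \Real^m$ be an origin-symmetric Borel set with $\mu(T^{-1} L) \geq e^{-l/2}$. If the points $T(3 e_i)$, $i \in \mathcal{I}$, are $\frac{1}{R} L$-separated, then:
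\[
R^2 \geq \frac{\sigma^2 e^l}{9 A} .
\]
\end{prop}
\begin{proof}
Put $U := T^{-1} L$, and let $P$ be the orthogonal projection onto $(\ker T)^\perp$. The sets $U + 3 R e_i = U + 3 R P e_i$, $i \in \mathcal{I}$, are disjoint. Since $U$ is origin-symmetric, $\mu(U + z) \geq \mu(U) \exp(-\abs{z}^2 / (2 \sigma^2))$ for all $z$. Moreover, $\sum_i \abs{P e_i}^2 \leq m$. By Jensen's inequality:
\[
1 \geq e^{-l/2} \sum_{i \in \mathcal{I}} \exp \brac{- \frac{9 R^2 \abs{P e_i}^2}{2 \sigma^2}} \geq e^{l/2} \exp \brac{- \frac{9 R^2 m}{2 \sigma^2 e^l}} .
\]
Taking logarithms and using $m \leq A l$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:JL} (2) and of the last assertion]
The $n$ points $3 e_i$ are $K$-separated, since their mutual distances are at least $3$. With $\sigma := 1 / (2 \, \E \norm{G})$, Markov's inequality gives $\mu(K) \geq 1/2$. Apply Proposition \ref{prop:negative} with $l = k = \log n$, together with the standard bound $\E \norm{G}_q \leq C \sqrt{\min(q,\log n)} \; n^{1/q}$. This proves (2).

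If a Banach space has cotype $2$, then (1) applies to all of its finite-dimensional subspaces. If it fails to have cotype $q'$ for some $q' > 2$, then by \cite{MP} there is $q \in (2,\infty]$ such that it contains $2$-isomorphic copies of $\ell_q^n$ for all $n$. By (2), no fixed constants $(R,A,B)$ can serve all of these subspaces.
\end{proof}

\section{Concluding Remarks} \label{sec:conclude}

\subsection{Lipschitz Images}

The upper bound in (\ref{eq:main}) used only properties (1) and (2) of Proposition \ref{prop:embed}. These persist if $F_s$ is replaced by $\mathcal{P}_s (\Phi - \int \Phi \, d\mu)$ for a $1$-Lipschitz map $\Phi$ between Euclidean spaces. The same proof therefore shows that for $X$ isotropic and log-concave in any dimension, $\Phi$ such a map with values in $\Real^n$, and $E = (\Real^n,\norm{\cdot})$:
\[
\E \norm{\Phi(X) - \E \Phi(X)} \leq C \sqrt{\Lambda(E)} \; \E \norm{G} .
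\]

\subsection{Dimension Reduction for the Cube}

For $K = [-1,1]^n$ we may take $\sigma^2 = c / \log n$ in Proposition \ref{prop:negative}, which gives $e^l \leq C A R^2 \log n$. With bounded $A$ and $R$, a linear map can thus keep only logarithmically many of the $n$ points $3 e_i$ separated. The linear version of the program fails for the cube even in its partial form. This explains why the treatment of the cube in \cite[Section 10]{MMP} has to use the convexity of the set being packed.

\subsection{What Remains}

Theorem \ref{thm:JL} does not decide the spaces which have cotype $q$ for every $q > 2$ but not cotype $2$. Theorem \ref{thm:main} is sharp in every space, but it is a statement about the covariance alone. When $E$ contains large cubes, the expected norm depends on higher moments of the linear functionals. That is the regime of the generalized Sudakov conjectures of \cite{Lat,MMP}, and we make no claim about them here.

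\end{document}
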